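\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,fullpage,amsthm}
\usepackage{enumerate}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{The Euclidean distortion of finite subsets of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how well finite subsets of $L_p$ can be represented in Hilbert space.
For $1\le p<2$, Lee, Mendel and Naor showed that $n$ points of $L_p$ embed with
{\em average} distortion $O_p((\log n)^{1/p-1/2})$. The corresponding worst case
bound was known only for $p=1$, by a theorem of Chang, Naor and Ren.
\smallskip

We prove that for every $1<p<\infty$, every $n$-point subset of $L_p$ embeds into
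$L_2$ with distortion $O_p((\log n)^{|1/p-1/2|})$. This is optimal, and it solves
the nonlinear Lewis problem of Naor and Ren. For $p\ge2$ we also determine the
dependence on $p$: up to universal constants, the largest possible distortion is
$\sqrt{\min\{p,\log n\}}\,(\log n)^{1/2-1/p}$. The upper bounds come from a square
function estimate for the heat flow on an arbitrary weighted graph.
\end{abstract}

\section{Introduction}

For a finite metric space $X$, let $c_2(X)$ be the least distortion of an
embedding of $X$ into $L_2$. Let $c_2^n(L_p)$ be the supremum of $c_2(X)$ over
the subsets $X\subseteq L_p$ with at most $n$ points. Bourgain's
theorem~\cite{bourgain} gives $c_2^n(L_p)=O(\log n)$ for every $p$. In the linear
theory, Lewis~\cite{lewis} proved that a $k$-dimensional subspace of $L_p$ is
$k^{|1/p-1/2|}$-isomorphic to Hilbert space, and one expects $\log n$ to take the
place of $k$ for finite sets.

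Evidence for this was given by Lee, Mendel and Naor~\cite{lmn}, using the work of
Marcus and Pisier~\cite{mp}. Their main theorem maps any $n$ points of $L_1$ into
$L_2$ with contraction $O(\sqrt{\log n})$ and with expansion that is bounded on
average. They note that the same holds in $L_p$, $1<p<2$, with contraction
$O_p((\log n)^{1/p-1/2})$. This leads to three problems.
\begin{enumerate}[I{.}]
\item For $1\le p<2$, is $c_2^n(L_p)=O_p((\log n)^{1/p-1/2})$? That is, can the
average be replaced by the maximum?
\item For $2<p<\infty$, is $c_2^n(L_p)=O_p((\log n)^{1/2-1/p})$?
\item How does $c_2^n(L_p)$ depend on $p$ when $p$ is large? In particular, is it
$o(\log n)$ whenever $p=o(\log n)$?
\end{enumerate}
Problems (I) and (II) form the {\em nonlinear Lewis problem} of Naor and
Ren~\cite[Question 1.3]{nr}, and the second question in (III) is their
Conjecture~1.2.

For $1\le p<2$, the bound $O((\log n)^{3/4})$ of Chawla, Gupta and
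R\"acke~\cite{cgr} was improved to $O(\sqrt{\log n}\log\log n)$ by Arora, Lee and
Naor~\cite{aln}, and to $O(\sqrt{\log n})$ by Chang, Naor and Ren~\cite{cnr}. The
last result settles (I) for $p=1$. For $p>2$, following partial results
in~\cite{bg,kps}, Naor and Ren~\cite{nr} obtained
$O(p^3\sqrt{\log n}\log\log n)$. To our knowledge, no bound of the form
$o(\sqrt{\log n})$ was known for any fixed $p\ne2$. The exponents in (I) and (II)
cannot be lowered. For $p<2$ this is shown by the discrete cube~\cite{enflo}, and
for $p>2$ by suitably embedded planar graphs (see~\cite{nr}).

Throughout, scalars are real and logarithms are natural. The notation
$\lesssim,\gtrsim,\asymp$ hides only universal constants.

\subsection{Results and techniques}

\noindent{\bf Euclidean distortion.} Our main result answers (I) and (II) for
every $p>1$.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and $q=\max\{p,\frac{p}{p-1}\}$. For every $n\ge2$ and every
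$n$-point set $X\subseteq L_p$ there is a map $F:X\to L_2$ such that
$$
\frac{\|x-y\|_p}{5\sqrt q\,(\log n)^{|1/p-1/2|}}\le\|F(x)-F(y)\|_2\le\|x-y\|_p,
\qquad x,y\in X.
$$
\end{theorem}

Together with~\cite{cnr} for $p=1$ and the lower bounds just quoted, this shows
that for each fixed $1\le p<\infty$ the order of growth of $c_2^n(L_p)$ is exactly
$(\log n)^{|1/p-1/2|}$. Unlike the maps of~\cite{lmn}, the map $F$ cannot in
general be linear, since linear maps may require distortion
$((n-1)/2)^{|1/p-1/2|}$ \cite[Lemma 3.1]{lmn}. Composing $F$ with the embeddings
of~\cite{jl,flm} shows that for $1<p<2$ every $n$-point subset of $L_p$ embeds into
$\ell_p^{O(\log n)}$ with distortion $O_p((\log n)^{1/p-1/2})$.
\bigskip

\noindent{\bf The dependence on $p$.} For $p\ge2$ the factor $\sqrt q$ in
Theorem~\ref{thm:main} is necessary, as long as $p\le\log n$. This gives a
complete answer to (III).

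\begin{theorem}\label{thm:sharp}
For every $2\le p\le\infty$ and $n\ge2$,
$$
c_2^n(L_p)\asymp\sqrt{\min\{p,\log n\}}\,(\log n)^{\frac12-\frac1p}.
$$
\end{theorem}

In particular, for $p=p(n)\ge2$ we have $c_2^n(L_p)=o(\log n)$ if and only if
$p=o(\log n)$. The lower bound in Theorem~\ref{thm:sharp} was suggested
in~\cite{nr}. We prove it with a version of the recursive expander construction
of Jaffe, Lee and Moharrami~\cite{jlm}. We do not determine the optimal
dependence on $p$ as $p\to1$. There a gap of at most $O(\sqrt{\log\log n})$
remains; see Remark~\ref{rem:one}.
\bigskip

\noindent{\bf Heat flow and change of density.} The earlier worst case bounds
treat each distance scale separately and then glue the scales together. We work
instead with the dual problem~\cite{llr}, which is to transfer an inequality
between two Dirichlet forms from real valued to $L_p$-valued functions. After a
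change of density, as in Lewis' theorem, this becomes a scalar $L_q$ estimate for
the gradient of the solution of a Poisson equation on a weighted graph.

The number of points enters only through the entropy dissipated by the heat flow.
We take this idea, and the choice of a vertex measure adapted to the edge weights,
from Gurel-Gurevich, Nachmias and Sachdeva~\cite{gns}. They used it to bound the
entrywise absolute value of the transfer current matrix by $2\log n$.
Interpolating a bound of that kind with the Hilbertian one gives twice the
exponent that we need.

The main new step is Lemma~\ref{lem:square}, which controls a square function on
an arbitrary graph with no dependence on $n$. The square function is a relative
of the Littlewood--Paley $g^*$ function of a semigroup~\cite{varopoulos}, and the
estimate is in the spirit of Chang, Wilson and Wolff~\cite{cww}. To obtain the
exact exponent we combine it with partial balayage~\cite{gs}. The use of balayage
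in place of a Calder\'on--Zygmund decomposition is due to Ouyang, Spector and
Stockdale~\cite{oss}, and was extended to manifolds and graphs
in~\cite{cjll,wang}. All of the analytic estimates that we need are proved below.

\section{A square function on weighted graphs}\label{section:square}

Let $X$ be a set of $n\ge2$ points and let $E$ be the set of its two-element
subsets. Orient each $e=\{x,y\}\in E$ arbitrarily, and write
$\nabla f(e)=f(y)-f(x)$ for $f:X\to\R$. A {\em weight} is a function
$a:E\to(0,\infty)$. Put
$$
\cE_a(f,g)=\sum_{e\in E}a_e\nabla f(e)\nabla g(e),\qquad \cE_a(f)=\cE_a(f,f).
$$
We write $b\preceq a$ if $\cE_b(f)\le\cE_a(f)$ for all $f:X\to\R$.

Fix a weight $a$ and a probability measure $\mu$ on $X$ of full support. We
abbreviate $\cE=\cE_a$, and take inner products of functions on $X$ in $L_2(\mu)$.
Define
$$
Lf(x)=\frac1{\mu(x)}\sum_{y\ne x}a_{xy}(f(x)-f(y)),\qquad
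\Gamma(f)(x)=\frac1{2\mu(x)}\sum_{y\ne x}a_{xy}(f(x)-f(y))^2.
$$
Then $\langle Lf,g\rangle=\cE(f,g)$ and
\begin{equation}\label{eq:product}
2fLf=L(f^2)+2\Gamma(f).
\end{equation}
The heat semigroup $P_t=e^{-tL}$ is self-adjoint and preserves constants. It has
the form $P_tf(x)=\int h_t(x,z)f(z)\,d\mu(z)$, where $h_t$ is symmetric, and
positive for $t>0$. As $t\to\infty$, $P_tf\to\int f\,d\mu$ and $P_tLf\to0$
exponentially fast. Our square function is
$$
Sf(x)=\left(\int_0^\infty P_t\big[(P_tLf)^2\big](x)\,dt\right)^{1/2}.
$$
For each $x$ the map $f\mapsto Sf(x)$ is a seminorm, and
\begin{equation}\label{eq:l2}
\int(Sf)^2\,d\mu=\int_0^\infty\langle Lf,P_{2t}Lf\rangle\,dt=\tfrac12\cE(f).
\end{equation}

The first lemma bounds the increments of $f$ in terms of $Sf$. Its proof adapts
the entropy argument of~\cite{gns}.

\begin{lemma}\label{lem:entropy}
There is a weight $\rho$ with the following properties.
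\begin{enumerate}
\item $\sum_e\beta_e\rho_e^2\le\frac14\log n$ for every weight $\beta\preceq a$.
\item $|f(x)-f(y)|\le2\rho_{xy}\,(Sf(x)+Sf(y))$ for all $f:X\to\R$ and $x\ne y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
$$
\rho_{xy}^2=\int_0^\infty\!\!\int\Big(\sqrt{h_t(x,z)}-\sqrt{h_t(y,z)}\Big)^2d\mu(z)\,dt.
$$
This is positive because $P_t$ is invertible. Fix $z$ and let $u_t=h_t(\cdot,z)$.
Since $(u-v)(\log u-\log v)\ge4(\sqrt u-\sqrt v)^2$ for $u,v>0$, we have
$$
-\frac{d}{dt}\int u_t\log u_t\,d\mu=\cE(u_t,\log u_t)\ge4\cE(\sqrt{u_t})
\ge4\cE_\beta(\sqrt{u_t}).
$$
The entropy $\int u_t\log u_t\,d\mu$ decreases from $\log(1/\mu(z))$ to $0$.
Integrating in $t$ and then in $z$ gives
$$
\sum_e\beta_e\rho_e^2\le\frac14\sum_z\mu(z)\log\frac1{\mu(z)}\le\frac14\log n.
$$
Taking $\beta=a$ shows in particular that $\rho$ is finite.

For (2), write $\eta_t=P_tLf$. Then $f-\int f\,d\mu=2\int_0^\infty P_t\eta_t\,dt$,
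so that
$$
f(x)-f(y)=2\int_0^\infty\!\!\int\Big(\sqrt{h_t(x,z)}-\sqrt{h_t(y,z)}\Big)
\Big(\sqrt{h_t(x,z)}+\sqrt{h_t(y,z)}\Big)\eta_t(z)\,d\mu(z)\,dt.
$$
The norm of $\sqrt{h_t(x,z)}\,\eta_t(z)$ in $L_2(d\mu(z)\,dt)$ is $Sf(x)$, and the
Cauchy--Schwarz inequality finishes the proof.
\end{proof}

For $\Omega\subsetneq X$, the form $\cE$ is an inner product on the functions that
vanish outside $\Omega$. Hence for each $f$ there is a unique such function
$f_\Omega$ with $Lf_\Omega=Lf$ on $\Omega$. We also put $f_X=f$. In all cases
$\cE(f,f_\Omega)=\cE(f_\Omega)$. The next lemma is a localized form
of~\eqref{eq:l2}.

\begin{lemma}\label{lem:square}
Let $f:X\to\R$ and $Z=(Sf)^2$.
\begin{enumerate}
\item $LZ\le\frac12(Lf)^2$ pointwise.
\item If $\lambda>0$ and $\Omega=\{Z>\lambda\}$, then
$\int(Z-\lambda)_+\,d\mu\le\frac12\cE(f_\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\eta=Lf$ and $\eta_t=P_t\eta$. By~\eqref{eq:product},
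$$
\frac{d}{dt}P_t(\eta_t^2)=-2LP_t(\eta_t^2)-2P_t\Gamma(\eta_t).
$$
Integrating over $t\ge0$ yields the identity
\begin{equation}\label{eq:LZ}
LZ=\frac12\eta^2-\int_0^\infty P_t\Gamma(\eta_t)\,dt,
\end{equation}
which implies (1).

If $\Omega=\emptyset$ then (2) is trivial, and if $\Omega=X$ it follows
from~\eqref{eq:l2}. In the remaining case let $L_\Omega g=\1_\Omega Lg$, acting on
the functions that vanish outside $\Omega$. This operator is positive definite.
Let $Q_tg=e^{-tL_\Omega}(\1_\Omega g)$ be the semigroup of the walk killed on
leaving $\Omega$. It is self-adjoint, and $0\le Q_tg\le P_tg$ whenever $g\ge0$. Put
$$
m_t=Q_t1,\qquad \tau=\int_0^\infty m_t\,dt=L_\Omega^{-1}\1_\Omega.
$$
Then $L\tau=1$ on $\Omega$. Outside $\Omega$ we have $L\tau\le0$, since $\tau$ is
nonnegative and vanishes there. Thus $(Z-\lambda)_+\le(Z-\lambda)L\tau$
everywhere, and by~\eqref{eq:LZ},
\begin{equation}\label{eq:test}
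\int(Z-\lambda)_+\,d\mu\le\langle\tau,LZ\rangle
\le\frac12\langle\tau,\eta^2\rangle-\int_0^\infty\langle Q_s\tau,\Gamma(\eta_s)\rangle\,ds.
\end{equation}
We now show that the two terms on the right nearly cancel.

For $c\in\R$ let $\phi_s=(\eta_s-c)^2$. By~\eqref{eq:product},
$\partial_s\phi_s=-L\phi_s-2\Gamma(\eta_s)$. Also
$L(\1_{X\setminus\Omega}\phi_s)\le0$ on $\Omega$. Hence for $0\le s\le t$,
$$
\frac{d}{ds}Q_{t-s}\phi_s
=Q_{t-s}\big[-L(\1_{X\setminus\Omega}\phi_s)-2\Gamma(\eta_s)\big]
\ge-2Q_{t-s}\Gamma(\eta_s).
$$
Writing $W_t=2\int_0^tQ_{t-s}\Gamma(\eta_s)\,ds$, we get
$W_t\ge Q_t\phi_0-\phi_t$ on $\Omega$. Given $z\in\Omega$ and $t>0$, choose
$c=\eta_t(z)$, so that $\phi_t(z)=0$. Then, at the point $z$,
$$
m_tW_t\ge m_t\big(Q_t(\eta^2)-2c\,Q_t\eta+c^2m_t\big)\ge m_t\,Q_t(\eta^2)-(Q_t\eta)^2.
$$
We integrate this inequality with respect to $d\mu(z)\,dt$. Its three terms give
\begin{align*}
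\int_0^\infty\langle m_t,W_t\rangle\,dt
&=2\int_0^\infty\!\!\int_s^\infty\langle m_{2t-s},\Gamma(\eta_s)\rangle\,dt\,ds
=\int_0^\infty\langle Q_s\tau,\Gamma(\eta_s)\rangle\,ds,\\
\int_0^\infty\langle m_t,Q_t(\eta^2)\rangle\,dt
&=\int_0^\infty\langle m_{2t},\eta^2\rangle\,dt=\frac12\langle\tau,\eta^2\rangle,\\
\int_0^\infty\langle Q_t\eta,Q_t\eta\rangle\,dt
&=\frac12\langle\eta,L_\Omega^{-1}(\1_\Omega\eta)\rangle
=\frac12\langle Lf,f_\Omega\rangle=\frac12\cE(f_\Omega).
\end{align*}
So the right hand side of~\eqref{eq:test} is at most $\frac12\cE(f_\Omega)$.
\end{proof}

Finally, we record the discrete form of partial balayage, with its standard proof.

\begin{lemma}\label{lem:balayage}
Let $w:X\to[0,\infty)$ and $\kappa>\int w\,d\mu$. There is $u:X\to[0,\infty)$ such
that $\widetilde w=w-Lu$ satisfies $0\le\widetilde w\le\kappa$ on $X$, and
$\widetilde w=\kappa$ on $\{u>0\}$.
\end{lemma}

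\begin{proof}
Consider $J(u)=\frac12\cE(u)+\langle\kappa-w,u\rangle$ on the cone $u\ge0$. With
$\bar u=\int u\,d\mu\ge0$ and $u_0=u-\bar u$, we have
$$
J(u)=\frac12\cE(u_0)-\langle w,u_0\rangle+\Big(\kappa-\int w\,d\mu\Big)\bar u.
$$
So $J$ is coercive on the cone and has a minimizer $u$. The first order conditions
say that $Lu+\kappa-w\ge0$, with equality where $u>0$. Where $u=0$ we have
$Lu\le0$, and hence $\widetilde w\ge w\ge0$.
\end{proof}

\section{Worst case Euclidean embedding of subsets of $L_p$}\label{section:main}

Theorem~\ref{thm:main} rests on the following change of density lemma. It is
essential that the weight $r$ does not depend on $f$ or $\psi$.

\begin{lemma}\label{lem:density}
Let $a,\alpha,\beta,\sigma$ be weights on the pairs of an $n$-point set $X$.
Assume that $\alpha\preceq a$, that $\beta\preceq a$, and that
$\pi_e=\alpha_e\sigma_e^2$ is a probability measure on $E$. Then there is a weight
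$r$ such that $\nu_e=\beta_er_e^2$ has total mass at most $1$ and the following
holds. If $f:X\to\R$ and $\psi:E\to\R$ satisfy
\begin{equation}\label{eq:poisson}
\cE_a(f,g)=\sum_{e\in E}\alpha_e\sigma_e\psi_e\nabla g(e)\qquad\textrm{for all }g:X\to\R,
\end{equation}
then for every $2<q<\infty$,
$$
\|\nabla f/r\|_{L_q(\nu)}\le5\sqrt q\,(\log n)^{\frac12-\frac1q}\,\|\psi\|_{L_q(\pi)}.
$$
\end{lemma}

\begin{proof}
We apply Section~\ref{section:square} with the weight $a$ and the probability
measure $\mu(x)=\frac12\sum_{e\ni x}\pi_e$. Let $k=\log n$ and $r=2\rho/\sqrt k$.
By Lemma~\ref{lem:entropy}, $\nu(E)\le1$, and for every $g:X\to\R$ and
$e=\{x,y\}$,
\begin{equation}\label{eq:pointwise}
|\nabla g(e)/r_e|^2\le2k\big(Sg(x)^2+Sg(y)^2\big).
\end{equation}
Given $f$ and $\psi$, put $s=q/2>1$ and
$$
G=|\nabla f|/r,\qquad Z=(Sf)^2,\qquad Y(x)=\frac1{\mu(x)}\sum_{e\ni x}\pi_e\psi_e^2.
$$
Since $Y(x)/2$ is an average of $\psi^2$ over the pairs containing $x$, Jensen's
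inequality gives
\begin{equation}\label{eq:Y}
\|Y\|_{L_s(\mu)}\le2\|\psi\|_{L_q(\pi)}^2.
\end{equation}
For $\Omega\subseteq X$, take $g=f_\Omega$ in~\eqref{eq:poisson}. Only pairs that
meet $\Omega$ contribute, so
$$
\cE(f_\Omega)\le\Big(\sum_{e\cap\Omega\ne\emptyset}\pi_e\psi_e^2\Big)^{1/2}
\cE_\alpha(f_\Omega)^{1/2}.
$$
As $\alpha\preceq a$, it follows that
\begin{equation}\label{eq:local}
\cE(f_\Omega)\le\int_\Omega Y\,d\mu.
\end{equation}

We first bound $Z$, by the argument of the Garsia--Neveu lemma~\cite{garsia}.
Lemma~\ref{lem:square}(2) and~\eqref{eq:local} give
$\int(Z-\lambda)_+\,d\mu\le\frac12\int_{\{Z>\lambda\}}Y\,d\mu$ for all
$\lambda>0$. Integrating against $s(s-1)\lambda^{s-2}\,d\lambda$ we find that
$\int Z^s\,d\mu\le\frac s2\int YZ^{s-1}\,d\mu$. By H\"older's inequality,
\begin{equation}\label{eq:Z}
\|Z\|_{L_s(\mu)}\le\frac s2\|Y\|_{L_s(\mu)}.
\end{equation}

Next we compare $G^2$ with the function $R=6Y+8Z$. We claim that for every
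$A\subseteq E$ there is $\theta:X\to[0,1]$ such that
\begin{equation}\label{eq:claim}
\int\theta\,d\mu\le2k\,\nu(A)\qquad\textrm{and}\qquad
\int_AG^2\,d\nu\le\int\theta R\,d\mu.
\end{equation}
If $2k\,\nu(A)\ge1$ we take $\theta=1$. This works because
$\int G^2\,d\nu=\cE_\beta(f)\le\cE(f)\le\int Y\,d\mu$, by~\eqref{eq:local}.

Otherwise let $w(x)=\mu(x)^{-1}\sum_{e\in A,\,e\ni x}\nu_e$, so that
$\int w\,d\mu=2\nu(A)<1/k$. Apply Lemma~\ref{lem:balayage} with $\kappa=1/k$, and
put $\Omega=\{u>0\}$ and $\theta=k\widetilde w$. Then $\1_\Omega\le\theta\le1$.
Since $\int Lu\,d\mu=0$, we also have $\int\theta\,d\mu=2k\,\nu(A)$.

Let $g=f-f_\Omega$. Then $Lg=0$ on $\Omega$, so Lemma~\ref{lem:square}(1) implies
$$
\langle w-\widetilde w,(Sg)^2\rangle=\big\langle u,L[(Sg)^2]\big\rangle
\le\frac12\langle u,(Lg)^2\rangle=0.
$$
Combining this with~\eqref{eq:pointwise}, the inequality
$(Sg)^2\le2Z+2(Sf_\Omega)^2$, and~\eqref{eq:l2}, we get
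$$
\int_A|\nabla g/r|^2\,d\nu\le2k\langle w,(Sg)^2\rangle\le2\langle\theta,(Sg)^2\rangle
\le4\langle\theta,Z\rangle+2\cE(f_\Omega).
$$
For the other part of $f$ we have
$\int|\nabla f_\Omega/r|^2\,d\nu=\cE_\beta(f_\Omega)\le\cE(f_\Omega)$. Therefore
$$
\int_AG^2\,d\nu\le8\langle\theta,Z\rangle+6\cE(f_\Omega).
$$
By~\eqref{eq:local}, $\cE(f_\Omega)\le\langle\theta,Y\rangle$, and~\eqref{eq:claim}
follows.

Now apply~\eqref{eq:claim} to $A=\{G^2>\lambda\}$. This gives
$$
\int(G^2-\lambda)_+\,d\nu\le\int\theta R\,d\mu-\lambda\nu(A)
\le\int\theta\Big(R-\frac\lambda{2k}\Big)d\mu
\le\int\Big(R-\frac\lambda{2k}\Big)_+d\mu.
$$
Integrating once more against $s(s-1)\lambda^{s-2}\,d\lambda$, we obtain
$\int G^q\,d\nu\le(2k)^{s-1}\int R^s\,d\mu$. By~\eqref{eq:Z} and~\eqref{eq:Y},
$$
\|G\|_{L_q(\nu)}^2\le(2k)^{1-2/q}(6+2q)\|Y\|_{L_s(\mu)}
\le20q\,k^{1-2/q}\|\psi\|_{L_q(\pi)}^2,
$$
as required.
\end{proof}

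\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $p\ne2$. Let $K=5\sqrt q\,(\log n)^{1/2-1/q}$, and note that
$\frac12-\frac1q=|\frac1p-\frac12|$. For $e=\{x,y\}$ write $d_e=\|x-y\|_p$. It is
enough to prove that for all weights $b\preceq a$,
\begin{equation}\label{eq:dual}
B:=\sum_eb_ed_e^2\le K^2A,\qquad\textrm{where }A:=\sum_ea_ed_e^2.
\end{equation}
This is the duality of~\cite{llr}, which we recall. Suppose that $c_2(X)>K$. Then
the box $\prod_e[d_e^2,K^2d_e^2]$ is disjoint from the closed convex cone of
squared Euclidean semimetrics on $X$. Choose a linear functional that is
nonnegative on the cone and negative on the box. Its positive and negative parts
$a$ and $b$ satisfy $\cE_b\le\cE_a$ and $B>K^2A$. Adding the same small constant
to $a$ and $b$ makes them weights that violate~\eqref{eq:dual}.

Choose representatives of the functions in $X$, and for $\omega\in[0,1]$ define
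$f_\omega:X\to\R$ by $f_\omega(x)=x(\omega)$. Then
$\int_0^1|\nabla f_\omega(e)|^p\,d\omega=d_e^p$ for every $e$.

Assume first that $p>2$, so that $q=p$. Apply Lemma~\ref{lem:density} with
$\alpha=a$, $\beta=b$ and $\sigma=d/\sqrt A$. The pair $f=f_\omega$,
$\psi=\nabla f_\omega/\sigma$ satisfies~\eqref{eq:poisson}. Raising the conclusion
of the lemma to the power $p$ and integrating over $\omega$ gives
$\|d/r\|_{L_p(\nu)}\le K\|d/\sigma\|_{L_p(\pi)}$. Since $\nu(E)\le1$,
$$
\sqrt B=\|d/r\|_{L_2(\nu)}\le\|d/r\|_{L_p(\nu)}\le K\|d/\sigma\|_{L_p(\pi)}=K\sqrt A.
$$

Now let $1<p<2$, so that $q$ is conjugate to $p$. This time apply
Lemma~\ref{lem:density} with $\alpha=b$, $\beta=a$ and $\sigma=d/\sqrt B$. For
every $\psi:E\to\R$ equation~\eqref{eq:poisson} has a solution $f$, because its
right hand side vanishes for constant $g$. Taking $g=f_\omega$, we get
$$
\int\psi\,\frac{\nabla f_\omega}{\sigma}\,d\pi=\cE_a(f,f_\omega)
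=\int\frac{\nabla f}{r}\cdot\frac{\nabla f_\omega}{r}\,d\nu
\le K\|\psi\|_{L_q(\pi)}\|\nabla f_\omega/r\|_{L_p(\nu)}.
$$
Hence $\|\nabla f_\omega/\sigma\|_{L_p(\pi)}\le K\|\nabla f_\omega/r\|_{L_p(\nu)}$.
Integrating the $p$th powers over $\omega$, we conclude that
$$
\sqrt B=\|d/\sigma\|_{L_p(\pi)}\le K\|d/r\|_{L_p(\nu)}\le K\|d/r\|_{L_2(\nu)}=K\sqrt A.
$$
This proves~\eqref{eq:dual} in both cases.
\end{proof}

\begin{remark}\label{rem:one}
The argument does not cover $p=1$, where we rely on~\cite{cnr}. For $1<p\le2$,
Theorem~\ref{thm:main}, the $O(\sqrt{\log n})$ bound of~\cite{cnr} and the example
of~\cite{enflo} together give
$$
1\lesssim\frac{c_2^n(L_p)}{(\log n)^{1/p-1/2}}
\lesssim\min\Big\{\frac1{\sqrt{p-1}},\,(\log n)^{1-1/p}\Big\}.
$$
For $n\ge16$ the minimum is $O(\sqrt{\log\log n})$, uniformly in $p$, as one sees
by comparing $p-1$ with $1/\log\log n$. We do not know whether the ratio is
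bounded by a universal constant.
\end{remark}

\section{The sharp dependence on $p$}\label{section:lower}

It remains to construct subsets of $L_p$ that match Theorem~\ref{thm:main} when
$p$ is large. As in~\cite{jlm}, we insert a layered expander into the Laakso graph
construction. The expander is chosen to have $e^{O(p)}$ vertices, which is small
enough that it affects the $\ell_p$ distortion only by a constant factor.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The upper bound is Theorem~\ref{thm:main} if $p\le\log n$. If $p>\log n$ it is
Bourgain's theorem, since then $(\log n)^{1/p}=O(1)$. For the lower bound we may
assume that $\log n\ge48$. Let
$$
M=8\left\lfloor\min\Big\{\frac p2,\frac{\log n}{48}\Big\}\right\rfloor,\qquad
m=\left\lfloor\frac{\log n}{6M}\right\rfloor\ge1.
$$
Thus $8\le M\le4p$ and $M\asymp\min\{p,\log n\}$.

Let $H$ be an $8$-regular multigraph on $N=64^M$ vertices whose random walk
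operator has norm at most $9/10$ on functions of mean zero. The
Margulis--Gabber--Galil graphs provide such an $H$ whenever $N$ is a perfect
square \cite[Theorem 8.2]{hlw}. Define a graph $H^*$ with layers $0,\ldots,M$ as
follows. The layers $0,1,M-1,M$ are single vertices, and the other layers are
copies of the vertex set of $H$. Two consecutive copies are joined according to
adjacency in $H$. Any other two consecutive layers are joined completely. We call
the vertices in layers $0$ and $M$ the terminals. They have degree $1$ and are at
distance $M$. The numbers of vertices and edges of $H^*$ are at most
$8MN\le\Lambda:=e^{5M}$.

Let $G_0$ be a single edge of length $1$. Obtain $G_j$ by replacing each edge of
$G_{j-1}$ with a copy of $H^*$ whose edges have length $M^{-j}$, identifying the
terminals with the endpoints of that edge. The vertex sets
$V_0\subseteq\cdots\subseteq V_m$ are nested isometrically, and we write $d$ for the
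shortest path metric on $V_m$. All degrees are at most $\Lambda$, and
$|V_m|\le\Lambda^m+1\le n$. Each vertex of $V_j$ is within $\frac12M^{1-j}$ of a
terminal of its copy of $H^*$. Summing a geometric series, each vertex of $V_m$ is
therefore within $M^{-j}$ of $V_j$.

We first show that
\begin{equation}\label{eq:c2}
c_2(V_m)\ge M\sqrt{m/320}.
\end{equation}
Let $F:V_m\to L_2$ be non-contracting, and let $K_j$ be the largest expansion of an
edge of $G_j$. Fix $j\ge1$, put $\delta=M^{-j}$, and consider the copy of $H^*$
that replaces an edge of $G_{j-1}$ with expansion $K_{j-1}$. Let
$\gamma_0,\ldots,\gamma_M$ be the random path between its terminals that follows
the stationary random walk of $H$ in the layers $2,\ldots,M-2$. Write
$\xi_i=F(\gamma_i)-\E F(\gamma_i)$ and $v_i=\E\|\xi_i\|_2^2$.

By the choice of $H$ we have
$\E\langle\xi_i,\xi_{i+1}\rangle\le\frac9{10}\sqrt{v_iv_{i+1}}$. (This is trivial if
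one of the two layers is a single vertex.) Hence
$$
\E\|F(\gamma_{i+1})-F(\gamma_i)\|_2^2
\ge\|\E F(\gamma_{i+1})-\E F(\gamma_i)\|_2^2+\frac{v_i+v_{i+1}}{10}.
$$
Averaging over $0\le i<M$, and using convexity and $v_0=v_M=0$, we get
$$
K_j^2\delta^2\ge\frac{\|F(\gamma_M)-F(\gamma_0)\|_2^2}{M^2}+\frac1{5M}\sum_iv_i
=K_{j-1}^2\delta^2+\frac1{5M}\sum_iv_i.
$$

Suppose that $M/4<i<3M/4$. A path in $G_j$ between two vertices of layer $i$ either
leaves the layers $2,\ldots,M-2$ of this copy, in which case it has at least $M/2$
edges, or projects to a walk in $H$. A ball of radius $M$ in $H$ has at most
$8^{M+1}\le N/2$ vertices. So an independent copy $\gamma_i'$ of $\gamma_i$
satisfies $d(\gamma_i,\gamma_i')\ge M\delta/2$ with probability at least
$\frac12$, and
$$
v_i=\frac12\E\|F(\gamma_i)-F(\gamma_i')\|_2^2\ge\frac{M^2\delta^2}{16}.
$$
There are at least $M/4$ such indices $i$. Thus $K_j^2\ge K_{j-1}^2+M^2/320$, which
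proves~\eqref{eq:c2}.

Next we embed $V_m$ into $\ell_p$ with distortion $O(m^{1/p})$. Let $\Phi$ be the
map whose coordinates are the $1$-Lipschitz functions
$$
\varphi_{j,v}(x)=\big(4M^{1-j}-d(x,v)\big)_+,\qquad1\le j\le m,\quad v\in V_j.
$$
Fix $x$ and $j$, and choose $x'\in V_{j-1}$ with $d(x,x')\le M^{1-j}$. If
$\varphi_{j,v}(x)\ne0$, then $v$ lies in a copy of $H^*$ that has a terminal at most
$5$ edges away from $x'$ in $G_{j-1}$. There are at most $\Lambda^6$ such
terminals, and hence at most $\Lambda^8$ such vertices $v$. Since $M\le4p$,
$$
\|\Phi(x)-\Phi(y)\|_p\le(2m\Lambda^8)^{1/p}\,d(x,y)\lesssim m^{1/p}\,d(x,y).
$$

For the reverse inequality, note that $V_m$ has diameter at most $3$. If
$d(x,y)<4M^{-m}$ then $\varphi_{m,x}(x)-\varphi_{m,x}(y)=d(x,y)$. Otherwise choose
$1\le j\le m$ with $4M^{-j}\le d(x,y)<4M^{1-j}$, and $v\in V_j$ with
$d(x,v)\le M^{-j}$. Then
$$
\varphi_{j,v}(x)-\varphi_{j,v}(y)\ge d(x,y)-2M^{-j}\ge\frac12d(x,y).
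$$
So $\Phi$ has distortion $O(m^{1/p})$. Together with~\eqref{eq:c2}, this gives
$$
c_2^n(L_p)\ge c_2(\Phi(V_m))\gtrsim Mm^{\frac12-\frac1p}
\gtrsim\sqrt M\,(\log n)^{\frac12-\frac1p},
$$
which is the required lower bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aln}
S.~Arora, J.~R. Lee, and A.~Naor.
\newblock Euclidean distortion and the sparsest cut.
\newblock {\em J. Amer. Math. Soc.}, 21(1):1--21, 2008.

\bibitem{bg}
Y.~Bartal and L.-A. Gottlieb.
\newblock Dimension reduction techniques for $\ell_p$, with applications.
\newblock arXiv preprint, 2014 version.

\bibitem{bourgain}
J.~Bourgain.
\newblock On {L}ipschitz embedding of finite metric spaces in {H}ilbert space.
\newblock {\em Israel J. Math.}, 52(1-2):46--52, 1985.

\bibitem{cnr}
A.~Chang, A.~Naor, and K.~Ren.
\newblock Random zero sets with local growth guarantees.
\newblock arXiv:2410.21931, 2024.

\bibitem{cww}
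S.-Y.~A. Chang, J.~M. Wilson, and T.~H. Wolff.
\newblock Some weighted norm inequalities concerning the {S}chr\"odinger operators.
\newblock {\em Comment. Math. Helv.}, 60(2):217--246, 1985.

\bibitem{cgr}
S.~Chawla, A.~Gupta, and H.~R\"acke.
\newblock Embeddings of negative-type metrics and an improved approximation to
generalized sparsest cut.
\newblock {\em ACM Trans. Algorithms}, 4(2), Article 22, 2008.

\bibitem{cjll}
R.~Chen, R.~Jiang, B.~Li, and H.-Q. Li.
\newblock The {C}oulhon--{D}uong conjecture for the {R}iesz transform on complete
{R}iemannian manifolds.
\newblock arXiv:2609.23503, 2026.

\bibitem{enflo}
P.~Enflo.
\newblock On the nonexistence of uniform homeomorphisms between $L_p$-spaces.
\newblock {\em Ark. Mat.}, 8:103--105, 1969.

\bibitem{flm}
T.~Figiel, J.~Lindenstrauss, and V.~D. Milman.
\newblock The dimension of almost spherical sections of convex bodies.
\newblock {\em Acta Math.}, 139(1-2):53--94, 1977.

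\bibitem{garsia}
A.~M. Garsia.
\newblock {\em Martingale inequalities: Seminar notes on recent progress}.
\newblock W. A. Benjamin, Reading, MA, 1973.

\bibitem{gns}
O.~Gurel-Gurevich, A.~Nachmias, and S.~Sachdeva.
\newblock A tight bound on localization of electrical flows.
\newblock arXiv:2605.24130, 2026.

\bibitem{gs}
B.~Gustafsson and M.~Sakai.
\newblock Properties of some balayage operators, with applications to quadrature
domains and moving boundary problems.
\newblock {\em Nonlinear Anal.}, 22(10):1221--1245, 1994.

\bibitem{hlw}
S.~Hoory, N.~Linial, and A.~Wigderson.
\newblock Expander graphs and their applications.
\newblock {\em Bull. Amer. Math. Soc.}, 43(4):439--561, 2006.

\bibitem{jlm}
A.~Jaffe, J.~R. Lee, and M.~Moharrami.
\newblock On the optimality of gluing over scales.
\newblock {\em Discrete Comput. Geom.}, 46(2):270--282, 2011.

\bibitem{jl}
W.~B. Johnson and J.~Lindenstrauss.
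\newblock Extensions of {L}ipschitz mappings into a {H}ilbert space.
\newblock {\em Contemp. Math.}, 26:189--206, 1984.

\bibitem{kps}
R.~Krauthgamer, N.~Petruschka, and S.~Sapir.
\newblock The power of recursive embeddings for $\ell_p$ metrics.
\newblock arXiv:2503.18508, 2025.

\bibitem{lmn}
J.~R. Lee, M.~Mendel, and A.~Naor.
\newblock Metric structures in $L_1$: dimension, snowflakes, and average distortion.
\newblock {\em European J. Combin.}, 26(8):1180--1190, 2005.

\bibitem{lewis}
D.~R. Lewis.
\newblock Finite dimensional subspaces of $L_p$.
\newblock {\em Studia Math.}, 63(2):207--212, 1978.

\bibitem{llr}
N.~Linial, E.~London, and Y.~Rabinovich.
\newblock The geometry of graphs and some of its algorithmic applications.
\newblock {\em Combinatorica}, 15(2):215--245, 1995.

\bibitem{mp}
M.~B. Marcus and G.~Pisier.
\newblock Characterizations of almost surely continuous $p$-stable random
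{F}ourier series and strongly stationary processes.
\newblock {\em Acta Math.}, 152(3-4):245--301, 1984.

\bibitem{nr}
A.~Naor and K.~Ren.
\newblock Euclidean embedding, randomized clustering, and {L}ipschitz extension for
finite and doubling subsets of $L_p$ when $p>2$.
\newblock {\em Ars Inveniendi Analytica}, Paper No.~2, 2026. arXiv:2502.10543.

\bibitem{oss}
Y.~Ouyang, D.~Spector, and C.~B. Stockdale.
\newblock A dimension-free weak-type $(1,1)$ bound for the vector {R}iesz transform
on $\R^n$.
\newblock arXiv:2608.18068, 2026.

\bibitem{varopoulos}
N.~Th. Varopoulos.
\newblock Aspects of probabilistic {L}ittlewood--{P}aley theory.
\newblock {\em J. Funct. Anal.}, 38(1):25--60, 1980.

\bibitem{wang}
Z.~Wang.
\newblock Endpoint {R}iesz transforms on normalized graphs.
\newblock arXiv:2609.28531, 2026.

\end{thebibliography}

\end{document}
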